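\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\supp}{\mathop{\rm supp}}

\begin{document}
\title[Partial data in two dimensions]{Partial data in two dimensions:
the boundary sets that determine the potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger equation on a simply connected planar domain,
with Dirichlet data supported in one open subset of the boundary and Neumann
data measured on another. We prove that these data determine the potential if
and only if the two sets do not lie in disjoint arcs. Uniqueness holds on
Lipschitz domains for every complex potential $q$ such that $H^1$ embeds
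compactly in $L^2(|q|dx)$, in particular for $q\in L^p$, $p>1$, and for
$q\in L\log L$. For smooth potentials that have a Dirichlet-to-Neumann map
there is exactly one further case of uniqueness, in which the closures of the
two sets meet. The proof sums complex geometrical optics solutions into a
fundamental solution common to both equations.
\end{abstract}
\maketitle

\section{\bf Introduction}

Calder\'on's problem \cite{C} asks whether voltages and currents measured on
the surface of a body determine its electrical conductivity. For a sufficiently
regular conductivity $\gamma$ it reduces to recovering the potential
$q=-\Delta\sqrt\gamma/\sqrt\gamma$ from the Dirichlet-to-Neumann (DN) map of
$\Delta+q$. In dimensions $n\ge3$ it was solved for smooth coefficients in
\cite{SU}, by means of complex geometrical optics solutions.

In two dimensions, with data on the whole boundary, uniqueness was proved in
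\cite{N} for $W^{2,p}$ conductivities and in \cite{AP} for bounded ones.
General potentials were first treated by Bukhgeim \cite{Bu}. His theorem was
extended to $L^p$ potentials with $p>2$ in \cite{BIY}, with $p>4/3$ in
\cite{BTW}, and recently with $p>1$ in \cite{CW} and \cite{F}.

Suppose now that the Dirichlet data are supported in an open set $\Gamma_D$ and
that the Neumann data are measured on an open set $\Gamma_N$. For $n\ge3$ see
\cite{BuU,KSU} and the recent papers \cite{O,CFKU,CJLT}. In two dimensions
Imanuvilov, Uhlmann and Yamamoto \cite{IUY1} proved uniqueness for
$C^{1+\alpha}$ potentials on a smooth simply connected domain, when $\Gamma_D$
is an arc and $\Gamma_N$ is an $\epsilon$-neighborhood of the complementary
arc. In \cite{IUY2} they allowed $\Gamma_D=\Gamma_N$ to be any open set. That
result was extended to Riemann surfaces in \cite{GT}, to $W^{1,p}$ potentials,
$p>2$, in \cite{IY}, and to bounded potentials in \cite[Corollary 1.6]{CFKU}.
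Its analogue for bounded conductivities is due to Harrach \cite{H}.

Less is known for disjoint sets. Uniqueness for $C^{2+\alpha}$ potentials was
proved in \cite{IUY3} when each set consists of two arcs and the four arcs
alternate. In the other direction, Daud\'e, Kamran and Nicoleau
\cite{DKN1,DKN2} found counterexamples with $\Gamma_D$ and $\Gamma_N$ at
opposite ends of a cylinder, possibly with corners.

In this paper we find all pairs $\Gamma_D,\Gamma_N$ for which uniqueness holds
on a simply connected domain. Of the potential we require only the standard
condition that makes the Dirichlet problem Fredholm in $H^1$.

Let $\Omega\subset\R^2$ be a bounded simply connected Lipschitz domain. Denote
by $\mathcal P(\Omega)$ the set of measurable $q:\Omega\to\C$ such that
$$
u\mapsto |q|^{1/2}u\quad\mbox{is compact from }H^1(\Omega)\mbox{ to }L^2(\Omega).
$$
This class lies in $L^1(\Omega)$ and contains $L^p(\Omega)$ for all $p>1$, the
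space $L\log L(\Omega)$ and the Kato class. For nonempty open sets
$\Gamma_D,\Gamma_N\subset\partial\Omega$ the partial Cauchy data are
\begin{equation}
\mathcal C_q=\left\{\left(u|_{\Gamma_D},\partial_\nu u|_{\Gamma_N}\right)\mid
(\Delta+q)u=0\mbox{ in }\Omega,\ u|_{\partial\Omega\setminus\Gamma_D}=0,\
u\in H^1(\Omega)\right\}.
\end{equation}
Here $\partial_\nu u|_{\Gamma_N}$ is the functional
$v\mapsto\int_\Omega(\nabla u\cdot\nabla v-quv)dx$ on those $v\in H^1(\Omega)$
whose trace has support in $\Gamma_N$.

We call $\Gamma_D$ and $\Gamma_N$ {\it linked} if there are four distinct
boundary points $a_1,b_1,a_2,b_2$, in this cyclic order, with
$a_1,a_2\in\Gamma_D$ and $b_1,b_2\in\Gamma_N$. Open sets that intersect are
linked. Two open sets fail to be linked exactly when they lie in disjoint open
arcs.

\begin{theorem}\label{main}
Let $\Gamma_D$ and $\Gamma_N$ be linked and let $q_1,q_2\in\mathcal P(\Omega)$.
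If $\mathcal C_{q_1}=\mathcal C_{q_2}$, then $q_1=q_2$.
\end{theorem}

The geometric condition is necessary.

\begin{theorem}\label{sharp}
Let $\partial\Omega$ be smooth and let $\Gamma_D$ and $\Gamma_N$ not be linked.

{\rm(i)} There are distinct real $q_1,q_2\in C^\infty(\overline\Omega)$ with
$\mathcal C_{q_1}=\mathcal C_{q_2}$.

{\rm(ii)} For every $k<\infty$ there are distinct real
$q_1,q_2\in C^k(\overline\Omega)$ with $\mathcal C_{q_1}=\mathcal C_{q_2}$, such
that zero is not a Dirichlet eigenvalue of $\Delta+q_1$ or $\Delta+q_2$.
\end{theorem}

One cannot take $k=\infty$ in (ii). For smooth potentials that have a DN map
the answer is different.

\begin{theorem}\label{touch}
Let $\partial\Omega$ be smooth. Consider the class of
$q\in C^\infty(\overline\Omega)$ for which zero is not a Dirichlet eigenvalue of
$\Delta+q$. The map $q\mapsto\mathcal C_q$ is injective on this class if and
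only if $\Gamma_D$ and $\Gamma_N$ are linked or
$\overline\Gamma_D\cap\overline\Gamma_N\ne\emptyset$.
\end{theorem}

For the DN map $\Lambda_\gamma$ of the equation ${\rm div}(\gamma\nabla u)=0$ we
obtain the following consequence.

\begin{corollary}\label{coro}
Let $\partial\Omega$ be smooth and let $\gamma_1,\gamma_2\in W^{2,p}(\Omega)$,
$p>1$, be positive on $\overline\Omega$ and equal on $\partial\Omega$. Assume
that $\Lambda_{\gamma_1}f=\Lambda_{\gamma_2}f$ on $\Gamma_N$ for all
$f\in H^{1/2}(\partial\Omega)$ vanishing outside $\Gamma_D$. If $\Gamma_D$ and
$\Gamma_N$ are linked, or if their closures meet and
$\gamma_1,\gamma_2\in C^\infty(\overline\Omega)$, then $\gamma_1=\gamma_2$.
\end{corollary}

The sets in \cite{IUY1} intersect, so Theorem \ref{main} contains the theorem
of that paper. Theorem \ref{sharp} shows that the latter is false for
$\epsilon=0$, and Theorem \ref{touch} shows that it remains true for
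$\epsilon=0$ if the potentials are smooth and have DN maps. As far as we know,
Theorem \ref{main} is new for disjoint sets already when the potentials are
merely bounded, for $\Gamma_D=\Gamma_N\neq\partial\Omega$ when they are
unbounded, and for full data when they belong to no $L^p$ with $p>1$. We do not
treat multiply connected domains, which are allowed in \cite{IUY2,GT,CFKU,H}.

The proofs in \cite{Bu,IUY1,IUY2,IUY3} apply stationary phase at the critical
points of a holomorphic phase. Our phases are conformal maps $\varphi+i\psi$
onto rectangles and have no critical points. We sum products of the
corresponding complex geometrical optics solutions into a kernel $K(x,y)$,
defined for $\varphi(x)<\varphi(y)$, which solves the equation for $q_2$ in $x$
and the equation for $q_1$ in $y$. Linked sets provide four phases whose
kernels fit together around the diagonal, and the result is a fundamental
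solution of both equations.

The idea of continuing such a mixed Green kernel is taken from \cite{O,CFKU},
where the continuation is carried out by local arguments. Here the kernel is
given by an explicit series. Carleman estimates obtained by truncating the
expansion of a Green function go back to Sawyer \cite{S}. The counterexamples
use the classical Moutard and Gelfand--Levitan transformations.

Section 2 contains the Carleman estimates. In Section 3 we construct the
solutions and the kernel. The uniqueness statements are proved in Section 4 and
the counterexamples are given in Section 5.

\section{\bf Carleman estimates with harmonic weights}

\noindent{\bf Notations.} We identify $\R^2$ with $\C$. We write $B(x,r)$ for
an open disc, $\D=B(0,1)$ and $L_j=\Delta+q_j$. The Dirichlet Green function of
$-\Delta$ in the domain at hand is $G$. A kernel $F(x,y)$ is identified with
the operator $f\mapsto\int F(\cdot,y)f(y)dy$, and we put $F^\top(x,y)=F(y,x)$
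and $(h\otimes g)(x,y)=h(x)g(y)$. For a positive weight $m\in\mathcal P$ let
$$
X=L^2(m\,dx),\qquad X'=L^2(m^{-1}dx).
$$
Then $H^1\subset X$, $X'\subset L^1\cap(H^1)^*$, and $G:X'\to H^1_0$ is bounded.
If $|q|\le m$, multiplication by $q$ has norm at most one from $X$ to $X'$.
Potentials are extended by zero outside their domain. A solution of
$(\Delta+q)u=0$ in an open set is a distributional solution with
$(1+|q|)|u|^2\in L^1_{loc}$. For such a function $qu\in H^{-1}_{loc}$, and hence
$u\in H^1_{loc}$.

\medskip

A conformal map $\Phi:\Omega'\to\Omega$ between bounded simply connected
Lipschitz domains extends to a homeomorphism of the closures, which is a
diffeomorphism if both domains are smooth \cite{Po}. By the invariance of the
Dirichlet integral and the Poincar\'e inequality, $u\mapsto u\circ\Phi$ is an
isomorphism of the spaces $H^1$. It preserves $H^1_0$ and the supports of
traces. We transform potentials, weights and right hand sides by
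$q\mapsto|\Phi'|^2q\circ\Phi$. Then the class $\mathcal P$, the equation, the
Green function, the norms of $X$ and $X'$ and the integrals $\int quv\,dx$ are
all invariant.

Let $Q=(0,\ell)\times(0,\pi)$, with points $\zeta=s+it$. For $k\ge1$ put
$$
h_k=\sinh(ks)\sin(kt),\quad g_k=\sinh(k(\ell-s))\sin(kt),\quad
c_k=\frac{2}{\pi k\sinh(k\ell)}.
$$
Separation of variables gives
\begin{equation}\label{green}
G(\zeta,\zeta')=\sum_{k=1}^\infty c_kh_k(\zeta)g_k(\zeta')\quad\mbox{for }s<s'.
\end{equation}
On all of $Q\times Q$ we define
\begin{equation}\label{Fn}
F_n=G-\sum_{k=1}^nc_k\,h_k\otimes g_k .
\end{equation}

\begin{proposition}\label{kernel}
There is $C=C(\ell)$ such that for $n\ge1$ and $n\le\tau\le n+1$
$$
|F_n(\zeta,\zeta')|\le Ce^{\tau(s-s')}
\log\left(1+\frac1{n|\zeta-\zeta'|}\right).
$$
\end{proposition}

\begin{proof}
Put $d=s-s'$, $d_+=\max(d,0)$, $\varrho=|\zeta-\zeta'|$ and
$\sigma_k=\sin(kt)\sin(kt')$. By continuity we may assume $d\ne0$. We use
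(\ref{green}), the symmetry of $G$ and the identity
$$
\sinh(ks)\sinh(k(\ell-s'))-\sinh(ks')\sinh(k(\ell-s))=\sinh(k\ell)\sinh(kd)
$$
to write
\begin{equation}\label{twosums}
F_n=\frac1\pi\sum_{k>n}\frac{\beta_k}{k}e^{-k|d|}\sigma_k
-\frac2\pi\sum_{k\le n}\frac{\sinh(kd_+)}{k}\sigma_k,
\end{equation}
where
$$
\beta_k=\frac{(1-e^{-2k\min(s,s')})(1-e^{-2k(\ell-\max(s,s'))})}{1-e^{-2k\ell}}.
$$
We have $2\sigma_k=\cos k(t-t')-\cos k(t+t')$ and
$\sin\frac{t+t'}2\ge|\sin\frac{t-t'}2|$. So the sum of $\sigma_k$ over any
interval of integers is bounded by $C/|t-t'|$.

The first sum in (\ref{twosums}) equals
$e^{-\tau|d|}\sum_{k>n}\alpha_k\sigma_k$ with
$\alpha_k=k^{-1}\beta_ke^{-(k-\tau)|d|}$. This sequence is the product of $1/k$
and four uniformly bounded monotone sequences. Hence for $N>n$ its total
variation on $k\ge N$ is at most $C/N$. Summation by parts bounds
$\sum_{k\ge N}\alpha_k\sigma_k$ by $C/(N|t-t'|)$, and comparison with a
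geometric series bounds it by $C/(N|d|)$. Thus
$$
\Big|\sum_{k\ge N}\alpha_k\sigma_k\Big|\le\frac C{N\varrho},\qquad N>n.
$$
If $n\varrho\ge1$ we take $N=n+1$. Otherwise we take $N=\lceil1/\varrho\rceil$,
and the terms with $n<k<N$ contribute at most $C\log(1/(n\varrho))$. Since
$e^{-\tau|d|}\le e^{\tau d}$, the first sum satisfies the required bound.

The second sum occurs only for $d>0$. It equals
$e^{nd}\sum_{k\le n}\alpha_k'\sigma_k$ with $\alpha'_k=e^{-nd}\sinh(kd)/k$. This
sequence is increasing and $\alpha'_n\le1/(2n)$. Considering $k\ge n/2$ and
$k<n/2$ separately, we also find $\alpha'_k\le n^{-1}e^{-(n-k)d/2}$. Therefore
$$
\Big|\sum_{k\le n}\alpha'_k\sigma_k\Big|\le
C\min\left(1,\frac1{n|t-t'|},\frac1{nd}\right)
\le C\log\left(1+\frac1{n\varrho}\right),
$$
and $e^{nd}\le e^{\tau d}$.
\end{proof}

The next theorem is the Carleman estimate that we need.

\begin{theorem}\label{carleman}
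Let $m\in\mathcal P(Q)$ be positive. There are numbers $\varepsilon_n\to0$ and a
constant $C$ such that for $f\in X'$ and $n\le\tau\le n+1$
\begin{align*}
\Vert e^{-\tau s}F_nf\Vert_X&\le\varepsilon_n\Vert e^{-\tau s}f\Vert_{X'},\\
\Vert e^{-\tau s}F_nf\Vert_{L^2(Q)}&\le Cn^{-1/2}\Vert e^{-\tau s}f\Vert_{X'}.
\end{align*}
The same estimates hold for $F_n^\top$ with $e^{\tau s}$ in place of
$e^{-\tau s}$.
\end{theorem}

\begin{proof}
By Proposition \ref{kernel} it suffices to estimate the operator with kernel
$\log(1+1/(n\varrho))$, where $\varrho=|\zeta-\zeta'|$. Let $\epsilon>0$. Since
$H^1(Q)\subset X$ is compact, there is $\lambda>0$ such that
$$
\Vert u\Vert_X^2\le\epsilon\left(\Vert\nabla u\Vert^2_{L^2(\R^2)}
+\lambda^2\Vert u\Vert^2_{L^2(\R^2)}\right),\qquad u\in H^1(\R^2).
$$
By duality $(\lambda^2-\Delta)^{-1}$ has norm at most $\epsilon$ from $X'$ to
$X$. Its kernel has the form $\mathcal B(\lambda\varrho)$, where $\mathcal B>0$
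and $\log(1+1/r)\le C_0\mathcal B(r)$ for $r\le1$, with an absolute constant
$C_0$. Hence for $n\ge\lambda$
$$
\log(1+1/(n\varrho))\le C_0\mathcal B(\lambda\varrho)+\lambda/n.
$$
The norm from $X'$ to $X$ is therefore at most
$C_0\epsilon+\lambda\Vert m\Vert_{L^1}/n$, which proves the first estimate. The
second follows from $\log(1+1/(n\varrho))\le(n\varrho)^{-1/2}$, the inclusion
$X'\subset L^1$ and Minkowski's inequality.
\end{proof}

Unique continuation follows in the usual way.

\begin{proposition}\label{ucp}
Let $q\in\mathcal P(\D)$ and let $u$ solve $(\Delta+q)u=0$ in a connected open
set $U\subset\R^2$. If $u$ vanishes on a nonempty open set, then $u=0$.
\end{proposition}

\begin{proof}
Otherwise some closed disc in $U$ meets $\supp u$ in a single point $p$, which
lies on its boundary. Choose a M\"obius coordinate $\zeta$ in which the disc
becomes $\{s\le1\}$, the point $p$ becomes $1+i\pi/2$, and the rectangle
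$\overline Q$ with $\ell=2$ corresponds to a subset of $U$. The transformed
potential, again denoted by $q$, lies in $\mathcal P(Q)$. Put $m=1+|q|$.

Let $\chi\in C_0^\infty(Q)$ equal one near $p$. Then $f=-(\Delta+q)(\chi u)$
belongs to $L^2$ and is supported in $\{s\ge1+\delta\}$ for some $\delta>0$.
Since $\Delta(\chi u)$ is orthogonal to harmonic functions,
$\chi u=F_n(q\chi u+f)$. For large $n$ Theorem \ref{carleman} gives
$\Vert e^{-ns}\chi u\Vert_X\le Ce^{-n(1+\delta)}$. Hence $u=0$ near $p$, a
contradiction.
\end{proof}

\section{\bf Complex geometrical optics solutions and the mixed kernel}

Let $\mathcal H^D$ and $\mathcal S_j^D$ be the spaces of $H^1$ solutions of
$\Delta u=0$ and of $L_ju=0$, respectively, whose traces have support in
$\Gamma_D$. Define $\mathcal H^N$ and $\mathcal S^N_j$ in the same way using
$\Gamma_N$. If $\mathcal C_{q_1}=\mathcal C_{q_2}$, then
\begin{equation}\label{orth}
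\int_\Omega(q_1-q_2)uv\,dx=0\qquad\mbox{for all }
u\in\mathcal S_1^D,\ v\in\mathcal S_2^N.
\end{equation}
Indeed, let $\widetilde u$ solve $L_2\widetilde u=0$ with the same partial Cauchy
data as $u$. Then $\int\nabla(u-\widetilde u)\cdot\nabla v\,dx$ equals
$\int(q_1u-q_2\widetilde u)v\,dx$ because the Neumann data agree. It also equals
$\int q_2(u-\widetilde u)v\,dx$ because $u-\widetilde u\in H^1_0$.

Condition (\ref{orth}) is conformally invariant. In this section we assume that
it holds with $\Omega=\D$ and $q_1,q_2\in\mathcal P(\D)$. The sets $\Gamma_D$
and $\Gamma_N$ need not be linked. We take $m=1+|q_1|+|q_2|$.

\subsection{The operator $T$}
Consider kernels
$$
F=G+\sum_i\xi_i\otimes\eta_i,\qquad\xi_i\in\mathcal H^D,\quad\eta_i\in\mathcal H^N,
$$
where the sum is finite. We call $F$ {\it admissible} if the inverses
$$
R_j^F=(1-Fq_j)^{-1},\qquad\widetilde R_j^F=(1-F^\top q_j)^{-1},\qquad j=1,2,
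$$
exist on $X$. For $f\in X'$ we have $-\Delta Ff=f$, and the trace of $Ff$ has
support in $\Gamma_D$. Hence $R_j^F$ maps $\mathcal H^D$ onto $\mathcal S_j^D$.
Likewise $\widetilde R_j^F$ maps $\mathcal H^N$ onto $\mathcal S_j^N$.

\begin{proposition}\label{transfer}
The operator $T=R_2^F(1-Fq_1):\mathcal S_1^D\to\mathcal S_2^D$ does not depend on
the admissible kernel $F$. If $u\in\mathcal S_1^D$ and the trace of
$\phi\in C^\infty(\overline\D)$ has support in $\Gamma_N$, then
\begin{equation}\label{weak}
\int_\D(Tu)L_2\phi\,dx=\int_\D uL_1\phi\,dx.
\end{equation}
\end{proposition}

\begin{proof}
Put $f=q_2Tu-q_1u$, so that $Tu-u=Ff$. For $g\in\mathcal H^N$ and
$v=\widetilde R_2^Fg$, condition (\ref{orth}) gives
$$
\int fg=\int f(v-F^\top q_2v)=\int(f-q_2Ff)v=\int(q_2-q_1)uv=0.
$$
Hence $Tu-u=Gf=F'f$ for every admissible $F'$. This says that
$(1-F'q_2)Tu=(1-F'q_1)u$, which is the first assertion. Next write
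$\phi=g+\phi_0$ with $g\in\mathcal H^N$ and $\phi_0\in H_0^1$. Then
$$
-\int(Tu-u)\Delta\phi=\int\nabla Gf\cdot\nabla\phi_0=\int f\phi_0=\int f\phi,
$$
which is (\ref{weak}).
\end{proof}

For admissible $F,F'$ with $F-F'=\sum_i\xi_i\otimes\eta_i$ we set
\begin{equation}\label{M}
M(F,F')=\sum_iR_2^F\xi_i\otimes\widetilde R_1^{F'}\eta_i .
\end{equation}

\begin{proposition}\label{cocycle}
For $f\in X'$ we have $R_1^FFf-R_1^{F'}F'f\in\mathcal S_1^D$ and
\begin{equation}\label{MT}
M(F,F')f=T\big(R_1^FFf-R_1^{F'}F'f\big).
\end{equation}
Consequently $M(F,F')+M(F',F'')=M(F,F'')$.
\end{proposition}

\begin{proof}
Let $w=R_1^FFf$ and $w'=R_1^{F'}F'f$. Then $w=F(f+q_1w)$ and $w'=F'(f+q_1w')$,
so
$$
(1-Fq_1)(w-w')=(F-F')(f+q_1w')=\sum_i\xi_i\int\eta_i(f+q_1w').
$$
Put $v_i=\widetilde R_1^{F'}\eta_i$. Substituting $\eta_i=v_i-F'^\top q_1v_i$, we
see that the last integral equals $\int v_if$. Thus
$w-w'=\sum_iR_1^F\xi_i\int v_if$. It remains to note that
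$TR_1^F\xi_i=R_2^F\xi_i$.
\end{proof}

\subsection{The phase function and the solutions}
Let $I\subset\Gamma_D$ and $J\subset\Gamma_N$ be disjoint closed arcs of positive
length. For a suitable $\ell$ there is a conformal map $\Phi=\varphi+i\psi$ of
$\D$ onto $Q$ that takes $J$ to the side $s=0$ and $I$ to the side $s=\ell$. On
the circle, $\psi$ increases by $\pi$ along $I$, decreases by $\pi$ along $J$,
and is constant on the two remaining arcs. Integrating by parts in the Schwarz
formula for $\Phi$, we obtain
\begin{equation}\label{phase}
\varphi(x)=\varphi(0)+\int_J\log|x-b|\,d\mu_J(b)-\int_I\log|x-a|\,d\mu_I(a),
\end{equation}
where $\mu_I$ and $\mu_J$ are the probability measures $|d\psi|/\pi$ on $I$ and
$J$.

We pull $h_k$, $g_k$ and $F_n$ back to $\D$ and keep the same letters. Then
$h_k\in\mathcal H^D$ and $g_k\in\mathcal H^N$. By Theorem \ref{carleman} there is
$n_0\ge1$ such that $\varepsilon_n\le1/2$ for $n\ge n_0$, and for these $n$ the
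kernel $F_n$ is admissible. For $k>n_0$ our complex geometrical optics solutions
are
\begin{equation}\label{cgo}
\begin{aligned}
u_k&=R_2^{F_{k-1}}h_k=h_k+e^{k\varphi}r_k\in\mathcal S_2^D,\\
v_k&=\widetilde R_1^{F_k}g_k=g_k+e^{k(\ell-\varphi)}\widetilde r_k\in\mathcal S_1^N.
\end{aligned}
\end{equation}
We have $|h_k|\le e^{k\varphi}$ and $|g_k|\le e^{k(\ell-\varphi)}$. Theorem
\ref{carleman} applies with $\tau=k$ to both $F_{k-1}$ and $F_k^\top$. It shows
that $\rho_k=|r_k|+|\widetilde r_k|$ satisfies
\begin{equation}\label{rho}
\Vert\rho_k\Vert_X\le C,\qquad\Vert\rho_k\Vert_{L^2(B(0,1/2))}\le Ck^{-1/2}.
\end{equation}

\subsection{Construction of $K$}
Fix an admissible kernel $E$, which may be unrelated to $I$ and $J$. Since
$M(F_{k-1},F_k)=c_ku_k\otimes v_k$, Proposition \ref{cocycle} gives
\begin{equation}\label{series}
M(E,F_n)=M(E,F_{n_0})+\sum_{n_0<k\le n}c_k\,u_k\otimes v_k .
\end{equation}

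\begin{proposition}\label{mixed}
As $n\to\infty$ the kernels {\rm(\ref{series})} converge almost everywhere on
$\{\varphi(x)<\varphi(y)\}$ to a kernel $K(x,y)$ with the following properties.

{\rm(i)} For almost every $y$, $L_2K(\cdot,y)=0$ in $\{\varphi<\varphi(y)\}$. For
almost every $x$, $L_1K(x,\cdot)=0$ in $\{\varphi>\varphi(x)\}$.

{\rm(ii)} Let $f\in L^2(\D)$ vanish on $\{\varphi<c\}$. Then
$Kf\in L^2(\{\varphi\le c'\},m\,dx)$ for $c'<c$. If
$\phi\in C^\infty(\overline\D)$ has support in $\{\varphi<c\}$ and its trace has
support in $\Gamma_N$, then
\begin{equation}\label{cauchy}
\int_\D(Kf)L_2\phi\,dx=\int_\D(R_1^EEf)L_1\phi\,dx.
\end{equation}

{\rm(iii)} There are functions $\rho_k\ge0$, $k\ge1$, satisfying
{\rm(\ref{rho})}, such that
$$
|(K-G)(x,y)|\le C\sum_{k\ge1}\frac{e^{k(\varphi(x)-\varphi(y))}}k
\big(\rho_k(x)+\rho_k(y)+\rho_k(x)\rho_k(y)\big).
$$
\end{proposition}

\begin{proof}
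By (\ref{cgo}),
$$
|c_ku_k(x)v_k(y)|\le Ck^{-1}e^{k(\varphi(x)-\varphi(y))}(1+\rho_k(x))(1+\rho_k(y)).
$$
Since $\sum k^{-2}\Vert\rho_k\Vert_X^2<\infty$, we have $\rho_k(y)=O(k)$ for
almost every $y$. This gives convergence almost everywhere. For each such $y$
the series also converges in $L^2(\{\varphi\le c'\},m\,dx)$ when
$c'<\varphi(y)$, so its sum is a solution in $x$. The other variable is treated
in the same way. This proves (i).

For (ii), note that the series converges in $L^2(m(x)m(y)dxdy)$ on
$\{\varphi\le c'\}\times\{\varphi\ge c\}$. Thus $M(E,F_n)f\to Kf$ in
$L^2(\{\varphi\le c'\},m\,dx)$. By Theorem \ref{carleman},
$$
\Vert e^{-n\varphi}R_1^{F_n}F_nf\Vert_X\le Ce^{-nc},
$$
so $R_1^{F_n}F_nf\to0$ in the same space. Now apply (\ref{weak}) to
$u=R_1^EEf-R_1^{F_n}F_nf$, use (\ref{MT}), and let $n\to\infty$.

For (iii), subtract (\ref{green}) from the series for $K$. By (\ref{cgo}) the
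terms with $k>n_0$ satisfy the stated bound. What remains is a finite sum of
tensor products of elements of $X$. We let $\rho_1$ be the sum of the moduli of
these elements and put $\rho_k=0$ for $1<k\le n_0$.
\end{proof}

\subsection{Exchanging the two potentials}\label{exchange}
Condition (\ref{orth}) is unchanged if we exchange $(q_1,\Gamma_D)$ with
$(q_2,\Gamma_N)$. The admissible kernels of the exchanged problem are the
transposes $F^\top$. By (\ref{M}) and Proposition \ref{cocycle}, the kernel that
it attaches to the pair $F^\top,F'^\top$ is
$$
\sum_i\widetilde R_1^F\eta_i\otimes R_2^{F'}\xi_i=-M(F',F)^\top=M(F,F')^\top .
$$
Exchanging $I$ and $J$ replaces $\varphi$ by $\ell-\varphi$ and $F_n$ by
$F_n^\top$. Hence Proposition \ref{mixed}, applied to the exchanged problem with
$E^\top$ in place of $E$, produces the kernel $K^\top$.

\section{\bf Proof of the uniqueness theorems}

Theorem \ref{main} is a consequence of the following proposition.

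\begin{proposition}\label{key}
Let $q_1,q_2\in\mathcal P(\Omega)$ satisfy {\rm(\ref{orth})} for a linked pair
$\Gamma_D,\Gamma_N$. Then $q_1=q_2$.
\end{proposition}

\begin{proof}
Any point of $\Omega$ can be sent to the center of $\D$ by a conformal map. So
we take $\Omega=\D$ and prove that $q_1=q_2$ near the origin.

\smallskip
{\it Step 1. Four phase functions.} Let $a_1,b_1,a_2,b_2$ be as in the
definition of linked sets. The chords $[a_1,a_2]$ and $[b_1,b_2]$ cross
transversally at an interior point $z$. For a vector $e\ne0$ we have
$\max_jb_j\cdot e\ge z\cdot e\ge\min_ia_i\cdot e$. At least one inequality is
strict, since $e$ is not orthogonal to both chords. Hence for small $\delta>0$
the four open convex cones
$$
\Sigma_{ij}=\{e\in\R^2\mid(b_j-a_i)\cdot e>2\delta|e|\}
$$
cover $\R^2\setminus\{0\}$. We also require $1-a_i\cdot b_j>2\delta$, which
means that $b_j$ and $-a_i$ belong to $\Sigma_{ij}$. The identity
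$(b_1-a_1)+(b_2-a_2)=(b_2-a_1)+(b_1-a_2)$ shows that
\begin{equation}\label{cones}
\Sigma_{11}\cap\Sigma_{22}\subset\Sigma_{12}\cup\Sigma_{21},\qquad
\Sigma_{12}\cap\Sigma_{21}\subset\Sigma_{11}\cup\Sigma_{22}.
\end{equation}

Let $\epsilon>0$ be small and put $V=B(0,\epsilon)$. Let $I_i\subset\Gamma_D$ and
$J_j\subset\Gamma_N$ be the closed arcs of length $\epsilon$ centered at $a_i$
and $b_j$. Let $\varphi_{ij}$ and $K_{ij}$ be the phase and the kernel
associated with $I_i$ and $J_j$. We use the same $E$ for all four kernels. By
(\ref{phase}), $\nabla\varphi_{ij}=a_i-b_j+O(\epsilon)$ in $V$, and so
\begin{equation}\label{slope}
\varphi_{ij}(x)-\varphi_{ij}(y)\le-\delta|x-y|\qquad
\mbox{for }x,y\in V,\ x-y\in\Sigma_{ij}.
\end{equation}
We claim that also
\begin{equation}\label{segment}
\varphi_{ij}<\varphi_{ij}(y)\quad\mbox{on the open segment from }y\in V
\mbox{ to }b_j.
\end{equation}
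Let $x=(1-t)y+tb_j$ with $0<t<1$, and let $a\in I_i$, $b\in J_j$. Then
$|x-b|\le(1-t)|y-b|+t\epsilon$, whereas
$$
|x-a|\ge(x-a)\cdot\frac{y-a}{|y-a|}\ge(1-t)|y-a|+t\delta.
$$
Since $|y-a|$ and $|y-b|$ are $1+O(\epsilon)$, it follows that
$|x-b|/|y-b|<|x-a|/|y-a|$. Now (\ref{phase}) gives (\ref{segment}).

\smallskip
{\it Step 2. The four kernels agree.} Choose $c>0$ such that all $\varphi_{ij}$
are at least $c$ on $V$. Fix $j$. Both $\varphi_{1j}$ and $\varphi_{2j}$ vanish
at $b_j$. So there is a disc $W$ centered at $b_j$ such that
$W\cap\partial\D\subset\Gamma_N$ and both phases are less than $c/2$ on
$W\cap\overline\D$.

Let $f\in L^2(V)$. The right hand side of (\ref{cauchy}) does not depend on the
arcs. Therefore $(K_{1j}-K_{2j})f$, extended by zero to $W\setminus\D$, solves
$L_2u=0$ in $W$. By Proposition \ref{ucp} it vanishes. Thus $K_{1j}=K_{2j}$
almost everywhere on $(W\cap\D)\times V$.

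For almost every $y\in V$ the function $K_{1j}(\cdot,y)-K_{2j}(\cdot,y)$ solves
$L_2u=0$ in the open set
$$
\{x\in\D\mid\varphi_{1j}(x)<\varphi_{1j}(y),\ \varphi_{2j}(x)<\varphi_{2j}(y)\}
$$
and vanishes on its subset $W\cap\D$. By (\ref{segment}) and (\ref{slope}) this
open set also contains the open segment from $y$ to $b_j$ and the convex set
$V\cap(y+\Sigma_{1j}\cap\Sigma_{2j})$. The segment meets the convex set, since
$b_j-y\in\Sigma_{1j}\cap\Sigma_{2j}$ for small $\epsilon$. Proposition \ref{ucp}
now shows that, almost everywhere in $V\times V$,
$$
K_{1j}(x,y)=K_{2j}(x,y)\quad\mbox{if }x-y\in\Sigma_{1j}\cap\Sigma_{2j}.
$$
The same argument applies to the exchanged problem of Section \ref{exchange} and
gives
$$
K_{i1}(x,y)=K_{i2}(x,y)\quad\mbox{if }x-y\in\Sigma_{i1}\cap\Sigma_{i2}.
$$
By (\ref{cones}) the kernels agree on the two remaining overlaps as well. They
therefore define a single kernel $K$ on $V\times V$, equal to $K_{ij}$ where
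$x-y\in\Sigma_{ij}$.

For almost all $x$ and $y$ we have $L_1K(x,\cdot)=0$ in $V\setminus\{x\}$ and
$L_2K(\cdot,y)=0$ in $V\setminus\{y\}$. Let $\rho_k$ now denote the sum of the
four functions given by Proposition \ref{mixed}(iii). Then (\ref{rho}) holds, and
by (\ref{slope})
\begin{equation}\label{KG}
|(K-G)(x,y)|\le C\sum_{k\ge1}\frac{e^{-\delta k|x-y|}}k
\big(\rho_k(x)+\rho_k(y)+\rho_k(x)\rho_k(y)\big).
\end{equation}

\smallskip
{\it Step 3. The singularity on the diagonal.} In $L^2(V\times V,m(y)dxdy)$ the
function $\rho_k(x)(1+\rho_k(y))$ has norm $O(k^{-1/2})$, and
$e^{-\delta k|x-y|}\rho_k(y)$ has norm $O(k^{-1})$. The kernel $G$ belongs to
this space because $m\in L^1$. Since (\ref{KG}) is symmetric in $x$ and $y$, we
conclude that
\begin{equation}\label{HS}
\int_V\int_V|K(x,y)|^2(m(x)+m(y))\,dxdy<\infty.
\end{equation}
Let $\rho_k^*$ be the Hardy--Littlewood maximal function of $\rho_k1_V$. By
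(\ref{KG}) the mean of $|(K-G)(x,\cdot)|$ over any disc $B(x,r)\subset V$ is at
most
$$
C\sum_{k\ge1}k^{-1}\big(\rho_k(x)+(1+\rho_k(x))\rho_k^*(x)\big).
$$
The $k$th term has norm $O(k^{-3/2})$ in $L^1(V)$. So for almost every $x$ these
means are bounded as $r\to0$.

Fix such a point $x$, for which moreover $q_1K(x,\cdot)\in L^1(V)$ and
$L_1K(x,\cdot)=0$ in $V\setminus\{x\}$. Put
$$
w(y)=-\frac1{2\pi}\int_V\log|y-y'|\,q_1(y')K(x,y')\,dy'.
$$
The mean in $y$ of $\big|\log|y-y'|\big|$ over $B(x,r)$ is at most
$C\big(1+\min(|\log r|,\big|\log|x-y'|\big|)\big)$. By dominated convergence the
mean of $|w|$ over $B(x,r)$ is $o(|\log r|)$. The function $(K-G)(x,\cdot)-w$ is
harmonic in $V\setminus\{x\}$, and by the mean value property it is
$o(\big|\log|x-y|\big|)$ as $y\to x$. Its singularity is therefore removable. We
argue in the same way in the other variable and obtain
\begin{equation}\label{delta}
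-L_1K(x,\cdot)=\delta_x,\qquad-L_2K(\cdot,y)=\delta_y\qquad\mbox{in }V
\end{equation}
for almost every $x$ and almost every $y$, respectively.

\smallskip
{\it Step 4. Conclusion.} Let $f\in L^2(V)$. By (\ref{HS}) and (\ref{delta}) the
functions $Kf$ and $K^\top f$ belong to $L^2(V,m\,dx)$ and satisfy
$$
-L_2Kf=f,\qquad-L_1K^\top f=f.
$$
In particular they belong to $H^1_{loc}(V)$. Take $g\in L^2(V)$ and
$\chi\in C_0^\infty(V)$, and put $u=\chi K^\top g$. Then $u$ is an $H^1$ function
with compact support, and $f=-L_1u$ belongs to $L^2(V)$. For every $h\in L^2(V)$
$$
\int hu=\langle-L_1K^\top h,u\rangle=\int(K^\top h)f=\int h\,Kf.
$$
Hence $u=Kf$, and so $L_2u=-f=L_1u$. Thus $(q_1-q_2)K^\top g=0$ for all $g$, that
is,
$$
(q_1-q_2)(y)K(x,y)=0\quad\mbox{almost everywhere in }V\times V.
$$
By (\ref{delta}), $K(\cdot,y)$ is not the zero function for almost every $y$.
Therefore $q_1=q_2$ in $V$.
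\end{proof}

\noindent{\bf Proof of sufficiency in Theorem \ref{touch}.}
By Theorem \ref{main} we may assume that there is a point
$p\in\overline\Gamma_D\cap\overline\Gamma_N$. We take $\Omega=\D$. Let
$\Lambda_j$ be the DN map of $L_j$. For open sets $A,A'\subset\partial\D$ write
$A\perp A'$ if $\Lambda_1g=\Lambda_2g$ on $A'$ for all $g\in C_0^\infty(A)$. This
relation is symmetric, because each $\Lambda_j$ is symmetric for the bilinear
pairing. By hypothesis $\Gamma_D\perp\Gamma_N$.

We claim that for every open arc $A$ with
$\overline A\subset\Gamma_N\setminus\{p\}$ there is a disc $W$ centered at $p$
such that
\begin{equation}\label{claim}
A\perp\Gamma_N\cap W.
\end{equation}
Fix a closed arc $I\subset\Gamma_D\setminus\{p\}$ and $r>0$ such that $B(p,4r)$
does not meet $I\cup A$. Let $W=B(p,\epsilon)$ with $\epsilon<r$, and choose a
closed arc $J\subset\Gamma_N\cap W$. By (\ref{phase}), $\varphi-\varphi(0)$ is at
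most $\log(2\epsilon/r)$ in $W$ and at least $\log(r/2)$ outside $B(p,2r)$. Thus
for small $\epsilon$ there is $c$ with
$$
\overline W\cap\overline\D\subset\{\varphi<c\}\subset B(p,2r).
$$
Since zero is not a Dirichlet eigenvalue, $G$ is admissible. We construct $K$
with $E=G$.

Let $g\in C^\infty_0(A)$ and let $w_j$ solve $L_jw_j=0$ with trace $g$. Take
$\chi\in C_0^\infty(B(p,3r))$ equal to one on $B(p,2r)$ and put
$f=-L_1(\chi w_1)$. Then $f$ vanishes on $\{\varphi<c\}$, and $R_1^GGf=\chi w_1$
because $\chi w_1\in H_0^1$. By (\ref{cauchy}) the function $w=Kf$ satisfies
$$
\int_\D wL_2\phi\,dx=\int_\D w_1L_1\phi\,dx
=-\int_{\partial\D}\phi\,\partial_\nu w_1\,d\sigma
$$
for all $\phi\in C_0^\infty(W)$ whose trace has support in $\Gamma_N$.

Taking $\phi$ with zero trace, we see that the odd reflection of $w$ in the
circle solves a Schr\"odinger equation with bounded potential near
$W\cap\partial\D$. By elliptic regularity $w$ vanishes on $W\cap\partial\D$ and
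is smooth up to this arc. The identity then gives
$\partial_\nu w=\partial_\nu w_1$ on $\Gamma_N\cap W$. On the other hand
$\partial_\nu w_2=\partial_\nu w_1$ on $\Gamma_D$, since $A\perp\Gamma_D$.

Both open sets accumulate at $p$. Hence the smooth functions $\partial_\nu w$,
$\partial_\nu w_1$ and $\partial_\nu w_2$ have the same Taylor series at $p$. So
the Cauchy data of $w-w_2$ vanish to infinite order at $p$. As $L_2(w-w_2)=0$,
the function $w-w_2$ itself vanishes to infinite order at $p$, and so does its
odd reflection. A solution of $|\Delta u|\le C|u|$ in a connected open set that
vanishes to infinite order at a point is zero \cite{A}. Therefore $w=w_2$ in
$W\cap\D$, and $\partial_\nu w_1=\partial_\nu w_2$ on $\Gamma_N\cap W$. Since $W$
does not depend on $g$, this proves (\ref{claim}).

Using (\ref{claim}) repeatedly we find four arcs $A_1,\dots,A_4$ in $\Gamma_N$,
with disjoint closures and successively closer to $p$, such that $A_k\perp A_l$
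for $k\ne l$. Renumber them in cyclic order. Then $A_1\cup A_3\perp A_2\cup A_4$.
By density of smooth traces, (\ref{orth}) holds for this linked pair.
Proposition \ref{key} gives $q_1=q_2$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{coro}.}
Sets that intersect contain disjoint linked subsets, so we may assume
$\Gamma_D\cap\Gamma_N=\emptyset$. Put $q_j=-\Delta\sqrt{\gamma_j}/\sqrt{\gamma_j}$,
which belongs to $L^p$. A function $u\in H^1$ solves $L_ju=0$ exactly when
$u/\sqrt{\gamma_j}$ solves the conductivity equation. In particular zero is not a
Dirichlet eigenvalue of $L_j$. If $u=0$ on $\Gamma_N$, the current there is
$\sqrt{\gamma_j}\,\partial_\nu u$. Hence $\mathcal C_{q_1}=\mathcal C_{q_2}$, and
$q_1=q_2$ by Theorem \ref{main} or Theorem \ref{touch}. Now $\sqrt{\gamma_1}$ and
$\sqrt{\gamma_2}$ solve the same uniquely solvable Dirichlet problem. \qed

\section{\bf Counterexamples}

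By a conformal map we may take $\Omega=\D$. We may also enlarge $\Gamma_D$ and
$\Gamma_N$. Suppose that $\Gamma_D$ is an arc and that both DN maps exist. Then
it suffices to compare them on $C_0^\infty(\Gamma_D)$, which is dense among the
$H^{1/2}$ functions vanishing outside $\Gamma_D$.

\subsection{The Moutard transformation}
Let $q_1\in C^1(\overline\D)$ be real and put
$\nabla^\perp=(-\partial_{x_2},\partial_{x_1})$. For solutions $u,v$ of $L_1u=0$
in $\D$ the field $u\nabla v-v\nabla u$ is divergence free. So there is a function
$[u,v]$, unique up to a constant, with
$$
\nabla[u,v]=u\nabla^\perp v-v\nabla^\perp u.
$$
It is constant on any boundary arc on which $u$ and $v$ vanish. The formula below
is the classical double Moutard transformation; see \cite{TT}, and \cite{CLZ} for
a recent application to eigenfunctions.

\begin{proposition}\label{moutard}
Let $\omega_1,\omega_2$ be linearly independent real solutions of $L_1\omega=0$,
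and suppose that $\Theta=[\omega_1,\omega_2]$ has no zeros. Put
$q_2=q_1+2\Delta\log|\Theta|$. If $L_1u=0$, then for any choice of the constants
in $[\omega_1,u]$ and $[\omega_2,u]$ the function
\begin{equation}\label{tilde}
\widetilde u=u+\frac{\omega_1[\omega_2,u]-\omega_2[\omega_1,u]}{\Theta}
\end{equation}
solves $L_2\widetilde u=0$. Moreover $q_2=q_1$ for at most one value of the
constant in $\Theta$.
\end{proposition}

\begin{proof}
Put $Y=\Theta\widetilde u$. From the definition of the bracket and
$\Delta\Theta=2\nabla\omega_1\cdot\nabla^\perp\omega_2$ we obtain
\begin{gather*}
\nabla Y=\Theta\nabla u+[\omega_2,u]\nabla\omega_1-[\omega_1,u]\nabla\omega_2,\\
L_1Y=2\nabla\Theta\cdot\nabla u-u\Delta\Theta,\qquad
2\nabla\Theta\cdot\nabla\omega_i=\omega_i\Delta\Theta.
\end{gather*}
Hence
$\Theta^2L_2(Y/\Theta)=\Theta L_1Y-2\nabla\Theta\cdot\nabla Y+Y\Delta\Theta=0$.

The equality $q_2=q_1$ means that $\Theta\Delta\Theta=|\nabla\Theta|^2$. If this
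holds for two values of the constant, then $\Delta\Theta=0$ and hence
$\nabla\Theta=0$. So $\omega_1$ and $\omega_2$ are proportional on an open set,
and by unique continuation everywhere.
\end{proof}

We shall use two observations. If $u$, $\omega_1$, $\omega_2$ and both brackets in
(\ref{tilde}) vanish on a boundary arc, then $u$ and $\widetilde u$ have the same
Cauchy data on it. If $\Theta\in C^2(\overline\D)$, then $q_2\to q_1$ uniformly as
the constant in $\Theta$ tends to infinity. We always take this constant large.
Then $q_2\ne q_1$, and zero is not a Dirichlet eigenvalue of $L_2$ unless it is
one of $L_1$.

\subsection{Necessity in Theorem \ref{touch}}
Suppose that the sets are not linked and that their closures do not meet. We may
then assume that they are arcs with disjoint closures. Choose closed arcs $A_1$
and $A_2$, one inside each of the two gaps between them. Let $q_1=0$, and let
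$\omega_i$ be harmonic with a nonzero smooth real trace supported in $A_i$. Then
$q_2\in C^\infty(\overline\D)$.

Let $u$ be harmonic with trace in $C_0^\infty(\Gamma_D)$. The functions $u$ and
$\omega_1$ vanish on an arc containing $\Gamma_N\cup A_2$, so we may take
$[\omega_1,u]=0$ there. Likewise we take $[\omega_2,u]=0$ on $\Gamma_N\cup A_1$.
Both products in (\ref{tilde}) then vanish on the whole circle. Thus
$\widetilde u$ and $u$ have the same trace, and the same normal derivative on
$\Gamma_N$. Hence $\mathcal C_{q_2}=\mathcal C_{q_1}$. \qed

\subsection{Proof of Theorem \ref{sharp}(i)}
Sets that are not linked lie in complementary open arcs. After a M\"obius
transformation we may assume, here and in Section \ref{finite}, that $\Gamma_D$
and $\Gamma_N$ are the upper and lower open semicircles.

Let $\lambda$ be a positive zero of the Bessel function $\mathcal J_1$. In polar
coordinates put
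$$
q_1=\lambda^2,\qquad\omega_1+i\omega_2=\mathcal J_1(\lambda r)e^{i\theta}.
$$
Then $\omega_1=\omega_2=0$ on $\partial\D$, and $q_2$ is real analytic on
$\overline\D$. Let $u\in H^1(\D)$ solve $L_1u=0$ and vanish on $\Gamma_N$. Both
brackets in (\ref{tilde}) belong to $H^1(\D)$, and we normalize them to vanish on
$\Gamma_N$. Then $\widetilde u-u\in H_0^1$ and
$\partial_\nu\widetilde u=\partial_\nu u$ on $\Gamma_N$. So
$\mathcal C_{q_1}\subset\mathcal C_{q_2}$.

Taking $u=0$ in (\ref{tilde}), we see that $\omega_1/\Theta$ and $\omega_2/\Theta$
solve $L_2\omega=0$. They vanish on $\partial\D$, and their bracket may be taken
to be $-1/\Theta$. The transformation that they define takes $q_2$ back to $q_1$.
This gives the opposite inclusion. \qed

\subsection{Proof of Theorem \ref{sharp}(ii)}\label{finite}
We replace the two eigenfunctions by Poisson kernels with poles at $\pm1$. Each
of them has to vanish to high order at the pole of the other. The next
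proposition provides a potential for which this happens.

\begin{proposition}\label{radial}
For every integer $N\ge2$ there is a real radial $q_1\in C^{4N-2}(\overline\D)$,
smooth away from the origin, with the following properties. Zero is not a
Dirichlet eigenvalue of $L_1$, and the convolution kernel $\mathcal N(\theta)$ of
the DN map satisfies $\mathcal N(\pi+\theta)=O(\theta^{2N})$ as $\theta\to0$.
\end{proposition}

\begin{proof}
We use the Gelfand--Levitan formulas \cite{GL} in the variable $t=-\log r$. For
$l=1,\dots,N$ let $\kappa_l=2N+l-\frac12$, and let $d_l>0$ be numbers to be chosen.
Let $\phi(t)$ be the column vector with entries $\sinh(\kappa_lt)$, and put
$$
Z(t)={\rm diag}(d_l^{-1})+\int_0^t\phi\phi^\top,\qquad\xi=Z^{-1}\phi,\qquad
\sigma=\phi\cdot\xi=(\log\det Z)'.
$$
With $\kappa={\rm diag}(\kappa_l)$ we have
$\kappa^2Z-Z\kappa^2=\phi'\phi^\top-\phi\phi'^\top$. Differentiating $\xi$ twice
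and using this identity gives $\xi''=(\kappa^2-2\sigma')\xi$. For integers $n\ge0$
put
$$
z_n=e^{-nt}(\kappa^2-n^2)^{-1}(\phi'+n\phi),\qquad y_n=e^{-nt}-\xi\cdot z_n.
$$
Then $z_n'=e^{-nt}\phi$, and therefore
$$
y_n''=(n^2-2\sigma')y_n,\qquad y_n(0)=1,\qquad
-y_n'(0)=n+\sum_l\frac{d_l\kappa_l^2}{\kappa_l^2-n^2}.
$$

Let $P={\rm diag}(r^{\kappa_l})$. The matrix $PZP$ is the sum of the positive
definite matrix with entries $1/(4\kappa_l+4\kappa_{l'})$ and of finitely many
multiples of $r^\alpha$ and $r^\alpha\log r$ with $\alpha\ge2\kappa_1=4N+1$. Hence
$$
q_1=2r^{-2}\sigma'=2\Delta\log\det(PZP)
$$
belongs to $C^{4N-2}(\overline\D)$, and $y_n=O(r^n)$ as $r\to0$. The functions
$y_{|n|}e^{in\theta}$, $n\in\mathbf Z$, are thus bounded solutions of $L_1u=0$ in
the punctured disc, and so they are solutions in $\D$. Their traces are
$e^{in\theta}$. By Green's formula a solution with zero trace also has zero normal
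derivative, and by unique continuation it vanishes. So the DN map exists, and its
eigenvalues are $-y_{|n|}'(0)$.

Summing the Fourier series and using $\sin(\kappa_l\pi)=(-1)^{l-1}$, we find for
$|\theta|<\pi$
$$
2\pi\mathcal N(\pi+\theta)=-\frac1{2\cos^2(\theta/2)}+\sum_le_l\cos(\kappa_l\theta),
\qquad e_l=(-1)^{l-1}\pi\kappa_ld_l.
$$
Let $\alpha_j$ be the derivative of order $2j$ of $1/(2\cos^2(\theta/2))$ at zero.
These numbers are positive. We need
$$
\sum_le_l(-\kappa_l^2)^j=\alpha_j,\qquad j=0,\dots,N-1.
$$
By Lagrange interpolation the solution $e_l$ is obtained from the polynomial
$\prod_{i\ne l}(\lambda+\kappa_i^2)/(\kappa_i^2-\kappa_l^2)$ on replacing each
power $\lambda^j$ by $\alpha_j$. Its sign is $(-1)^{l-1}$, so the corresponding
$d_l$ are positive.
\end{proof}

Take $N\ge2$ with $2N-3\ge k$, and let $q_1$ be as in Proposition \ref{radial}.
Let $\omega_1$ be the Poisson kernel of $L_1$ with pole at the point $1$, and put
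$\omega_2(x)=\omega_1(-x)$. The function $\omega_1$ differs from the harmonic
Poisson kernel by an element of $W^{2,p}\cap H_0^1$, $1<p<2$, which is bounded.
It is smooth up to $\partial\D\setminus\{1\}$, where it vanishes and has normal
derivative $\mathcal N$. Rescaled boundary estimates give
$|\partial^\alpha\omega_1|\le C_\alpha|x-1|^{-1-|\alpha|}$ near $1$.

By the equation and Proposition \ref{radial}, the smooth function $\omega_2$ is
$O(|x-1|^{2N+1})$ near $1$. Therefore
$|\partial^\alpha\nabla\Theta|\le C_\alpha|x-1|^{2N-1-|\alpha|}$ there, and
similarly near $-1$. It follows that $\Theta\in C^{2N-1}(\overline\D)$ and
$q_2\in C^k(\overline\D)$.

Let $u$ solve $L_1u=0$ with trace in $C_0^\infty(\Gamma_D)$, and normalize both
brackets in (\ref{tilde}) to vanish on $\Gamma_N$. Near $1$ we have $u=O(|x-1|)$,
and hence
$$
\nabla[\omega_1,u]=O(|x-1|^{-1}),\qquad\nabla[\omega_2,u]=O(|x-1|^{2N+1}).
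$$
Integrating from $\Gamma_N$ along circles centered at $1$, we get
$[\omega_1,u]=O(1)$ and $[\omega_2,u]=O(|x-1|^{2N+2})$. The same holds near $-1$
with the indices exchanged. Thus $\widetilde u-u$ has a bounded gradient. It
vanishes on $\partial\D\setminus\{\pm1\}$, and its normal derivative vanishes on
$\Gamma_N$. Hence $\mathcal C_{q_1}=\mathcal C_{q_2}$. \qed

\begin{thebibliography}{CFKU}

\bibitem[A]{A} N. Aronszajn, \textit{A unique continuation theorem for solutions of
elliptic partial differential equations or inequalities of second order},
J. Math. Pures Appl. 36 (1957), 235--249.

\bibitem[AP]{AP} K. Astala and L. P\"aiv\"arinta, \textit{Calder\'on's inverse
conductivity problem in the plane}, Ann. of Math. 163 (2006), 265--299.

\bibitem[BIY]{BIY} E. Bl{\aa}sten, O. Imanuvilov and M. Yamamoto, \textit{Stability
and uniqueness for a two-dimensional inverse boundary value problem for less
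regular potentials}, Inverse Probl. Imaging 9 (2015), 709--723.

\bibitem[BTW]{BTW} E. Bl{\aa}sten, L. Tzou and J.-N. Wang, \textit{Uniqueness for the
inverse boundary value problem with singular potentials in 2D}, arXiv:1704.06397.

\bibitem[Bu]{Bu} A. Bukhgeim, \textit{Recovering a potential from Cauchy data in the
two-dimensional case}, J. Inverse Ill-Posed Probl. 16 (2008), 19--33.

\bibitem[BuU]{BuU} A. Bukhgeim and G. Uhlmann, \textit{Recovering a potential from
partial Cauchy data}, Comm. Partial Differential Equations 27 (2002), 653--668.

\bibitem[C]{C} A. P. Calder\'on, \textit{On an inverse boundary value problem},
Seminar on Numerical Analysis and its Applications to Continuum Physics,
Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.

\bibitem[CFKU]{CFKU} C. C\^arstea, A. Feizmohammadi, K. Krupchyk and G. Uhlmann,
\textit{The anisotropic Calder\'on problem and its linearizations from local
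boundary measurements}, arXiv:2612.32591.

\bibitem[CW]{CW} C. C\^arstea and J.-N. Wang, \textit{Uniqueness for the inverse
Schr\"odinger problem in the plane with $L^p$ potentials, $p>1$}, arXiv:2609.28046.

\bibitem[CJLT]{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, \textit{Determining
Schr\"odinger potentials on Riemannian manifolds}, arXiv:2609.18711.

\bibitem[CLZ]{CLZ} Z. Chen, C.-G. Long and S. Zhang, \textit{Sharp universal bound on
the multiplicity of Dirichlet, Neumann, and Robin eigenvalues on bounded plane
domains}, arXiv:2611.39408.

\bibitem[DKN1]{DKN1} T. Daud\'e, N. Kamran and F. Nicoleau, \textit{On the hidden
mechanism behind non-uniqueness for the anisotropic Calder\'on problem with data on
disjoint sets}, arXiv:1701.09056.

\bibitem[DKN2]{DKN2} T. Daud\'e, N. Kamran and F. Nicoleau, \textit{A survey of
non-uniqueness results for the anisotropic Calder\'on problem with disjoint data},
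arXiv:1803.00910.

\bibitem[F]{F} A. Feizmohammadi, \textit{The planar Calder\'on problem for $L^p$
potentials}, arXiv:2609.28047.

\bibitem[GL]{GL} I. M. Gelfand and B. M. Levitan, \textit{On the determination of a
differential equation from its spectral function}, Izv. Akad. Nauk SSSR Ser. Mat.
15 (1951), 309--360.

\bibitem[GT]{GT} C. Guillarmou and L. Tzou, \textit{Calder\'on inverse problem with
partial data on Riemann surfaces}, Duke Math. J. 158 (2011), 83--120.

\bibitem[H]{H} B. Harrach, \textit{The planar Calder\'on problem with local boundary
measurements}, arXiv:2612.41631.

\bibitem[IUY1]{IUY1} O. Imanuvilov, G. Uhlmann and M. Yamamoto, \textit{Partial data
for the Calder\'on problem in two dimensions}, arXiv preprint, September 2008.

\bibitem[IUY2]{IUY2} O. Imanuvilov, G. Uhlmann and M. Yamamoto, \textit{The Calder\'on
problem with partial data in two dimensions}, J. Amer. Math. Soc. 23 (2010),
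655--691.

\bibitem[IUY3]{IUY3} O. Imanuvilov, G. Uhlmann and M. Yamamoto, \textit{Inverse
boundary value problem by measuring Dirichlet data and Neumann data on disjoint
sets}, Inverse Problems 27 (2011), 085007.

\bibitem[IY]{IY} O. Imanuvilov and M. Yamamoto, \textit{Inverse boundary value problem
for Schr\"odinger equation in two dimensions}, SIAM J. Math. Anal. 44 (2012),
1333--1339.

\bibitem[KSU]{KSU} C. Kenig, J. Sj\"ostrand and G. Uhlmann, \textit{The Calder\'on
problem with partial data}, Ann. of Math. 165 (2007), 567--591.

\bibitem[N]{N} A. Nachman, \textit{Global uniqueness for a two-dimensional inverse
boundary value problem}, Ann. of Math. 143 (1996), 71--96.

\bibitem[O]{O} OpenAI, \textit{Smooth anisotropic uniqueness in the Calder\'on problem
from one boundary patch}, preprint, September 24, 2026, github.com/openai/math.

\bibitem[Po]{Po} Ch. Pommerenke, \textit{Boundary Behaviour of Conformal Maps},
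Springer, Berlin, 1992.

\bibitem[S]{S} E. Sawyer, \textit{Unique continuation for Schr\"odinger operators in
dimension three or less}, Ann. Inst. Fourier 34 (1984), 189--200.

\bibitem[SU]{SU} J. Sylvester and G. Uhlmann, \textit{A global uniqueness theorem for
an inverse boundary value problem}, Ann. of Math. 125 (1987), 153--169.

\bibitem[TT]{TT} I. A. Taimanov and S. P. Tsarev, \textit{Two-dimensional rational
solitons and their blowup via the Moutard transformation}, Theoret. and Math. Phys.
157 (2008), 1525--1541.

\end{thebibliography}
\end{document}
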